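\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\T}{{\mathrm{\scriptscriptstyle T}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\textbf{Disjoint Edges and the Size of Three-chromatic Cliques}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A family of $k$-sets is a three-chromatic clique if any two of its members intersect and every
two-colouring of the ground set makes some member monochromatic. Without the intersection
requirement $O(k^22^k)$ sets suffice, and Erd\H{o}s and Lov\'asz left open in 1975 whether the
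requirement increases the minimum at all. We show that for large $k$ it increases the minimum by a
factor larger than any power of $k$: every three-chromatic clique has more than $2^k\exp(k^c)$
members, where $c>0$ is an absolute constant. The same bound holds for the larger of two
$k$-uniform families each of which consists of the minimal transversals of the other. The proof
shows that in a smaller family a monochromatic edge can be chosen so that its inclusion
probabilities respond to the colouring in only a few directions. Drawing the colours afresh in
those directions produces two disjoint edges.
\end{abstract}

\section{Introduction}

A hypergraph is two-colourable if its vertices can be coloured black and white with no edge
monochromatic. Let $m(k)$ be the least number of edges in a $k$-uniform hypergraph that is not
two-colourable. \citet{erdos63,erdos64} proved that $2^{k-1}\leq m(k)=O(k^22^k)$. A hypergraph is a
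clique if any two of its edges intersect. For $k\geq2$ every $k$-uniform clique can be coloured
with three colours, and those that need three include the Fano plane and the family of all
$k$-subsets of a set of size $2k-1$. Let $m^*(k)$ be the least number of edges in such a clique.
\citet{el75} showed, by iterating the Fano plane, that $m^*(k)\leq7^{(k-1)/2}$ when $k$ is a power
of three, and they left open even whether $m^*(k)$ exceeds $m(k)$.

The usual lower bounds colour the vertices at random and then repair the monochromatic edges. They
make no use of intersections, so they cannot pass the barrier $k^22^k$. The obvious consequence of
intersection, that some vertex lies in a fraction $1/k$ of the edges, is not enough by itself. The
random construction of \citet{erdos64} has of the order of $k^2$ vertices, so its vertices are
already this frequent, and a positive proportion of its pairs of edges intersect. A proof has to
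exploit the fact that there is no disjoint pair at all.

We show that $m^*(k)>2^k\exp(k^c)$ for all large $k$, with an absolute constant $c>0$. Hence
$m^*(k)/m(k)$ grows faster than every power of $k$, which answers the question of Erd\H{o}s and
Lov\'asz for all large $k$. Equivalently, a $k$-uniform hypergraph with at most $2^k\exp(k^c)$
edges is either two-colourable or has two disjoint edges.

The proof constructs the two edges. In a small family, a black edge chosen from a random colouring
reveals little about the colouring beyond the fact that it is black. After fixing the colours of
some vertices, we may assume that no other vertex is likely to belong to it. We then choose a white
edge in which no system of disjoint pairs of vertices is well represented. Both choices retain
small inclusion probabilities even when the colouring is almost known. The main step shows that
those of the white edge respond to the colours through a matrix of nearly low rank. We take the two
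edges from two colourings that are generated by the same noise, except in the few directions that
this matrix detects. The edges can then meet only where the colourings disagree, and their expected
intersection tends to zero.

To our knowledge, the published lower bounds for $m^*(k)$ are those inherited from $m(k)$. The
bound of Erd\H{o}s was improved by \citet{beck78}, and to the order $(k/\log k)^{1/2}2^k$ by
\citet{rs00}; short proofs by random greedy colouring are due to \citet{pluhar09} and \citet{ck15}.
\citet{gebauer13} constructed explicit hypergraphs with $2^{k+o(k)}$ edges that are not
two-colourable, without the intersection requirement. \citet{rc20} survey these problems, and
\citet{bgs22} study another question of Erd\H{o}s and Lov\'asz about cliques, the number of distinct
intersection sizes. The counting bound and the existence of a frequent vertex are also the basis of
the duality test of \citet{fk96}.

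Several of our tools are borrowed. Querying frequent variables until none is left is familiar from
\citet{ir89} and \citet{kss11}. The comparison between a structure found in a random set and one
planted in it follows \citet{aco08} and \citet{mnsz22}. Revealing a product measure along a
Brownian path, and computing covariances along that path, is the method of
\citet{eldan13,eldan22}, and adaptive projections of the driving noise are used in discrepancy
theory \citep{lm15}. The low-rank approximation uses Maurey's sampling argument \citep{pisier81},
in which a small sample of an edge locates the rest of it, much as a fingerprint determines a
container \citep{bms15,st15}.

\section{Colourings and selected edges}

\subsection{Setting and the main result}

We allow different families for the two colours. Let $\cA$ and $\cB$ be families of $k$-subsets of
a finite set $V$. We call them dual if
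\begin{enumerate}
\item[(a)] every colouring of $V$ has a black member of $\cA$ or a white member of $\cB$;
\item[(b)] every member of $\cA$ meets every member of $\cB$.
\end{enumerate}
A three-chromatic clique is a family that is dual to itself. Applying (a) to a uniform colouring
gives the usual bound $|\cA|+|\cB|\geq2^k$.

\begin{theorem}\label{thm:main}
Let $c=10^{-5}$. For all sufficiently large $k$, dual families of $k$-sets satisfy
\[
\max(|\cA|,|\cB|)>2^k\exp(k^c).
\]
In particular, $m^*(k)>2^k\exp(k^c)$ for all sufficiently large $k$.
\end{theorem}

The proof is completed in \S~\ref{sec:proof}. Until then we suppose that $\cA$ and $\cB$ satisfy
(a) and that each has at most $2^ke^D$ members, where
\begin{equation}\label{eq:param}
D=k^c,\qquad \delta=D/k,\qquad \theta=D^{-2},\qquad L=D^{46}.
\end{equation}
Inequalities are asserted for large $k$; in particular, $4\log k\leq L$ and $L^{220}\leq k$. No
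estimate depends on $|V|$. We write $1_b$ for the indicator vector of a set $b$. The symbols
$\|\cdot\|$ and $\ip{\cdot}{\cdot}$ denote the Euclidean norm and inner product for vectors and the
Frobenius ones for matrices, and $\|\cdot\|_{\op}$ is the operator norm.

\subsection{Selection rules and their deficiency}

A selection rule $\pi$ on a finite ground set assigns to each subset $x$ a probability distribution
$\pi_x$ on the subsets of $x$. Let $r$ be a vector with entries in $(0,1)$. To run the rule at $r$,
draw a set $X$ that contains each vertex $i$ independently with probability $r_i$, and then draw
the selected set $R$ from $\pi_X$. Write $\pi^r(b)=\pr(R=b)$ and $r^b=\prod_{i\in b}r_i$. The
deficiency of the rule at $r$ is
\begin{equation}\label{eq:def}
\Delta(r)=E\log\{\pi_X(R)\,r^R/\pi^r(R)\}.
\end{equation}
By Bayes' formula this is the average, over the value $b$ of $R$, of the Kullback--Leibler
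divergence of the law of $X$ given $R=b$ from the planted law, which is the unconditional law of
$X\cup b$. The deficiency thus measures what the selected set reveals about the vertices outside
it. A scalar in place of $r$ stands for a constant vector.

\begin{lemma}\label{lem:def}
Every selection rule has the following properties.
\begin{enumerate}
\item[(i)] If $\pi_x(b)\leq w(b)$ for all $x$ and $b$, then $\Delta(r)\leq\log\sum_bw(b)r^b$.
\item[(ii)] If $r$ is random, with independent entries and mean $p$, then $E\Delta(r)\leq\Delta(p)$.
\item[(iii)] The residuals $\rho_j=\pr(j\in X\mid R)-r_j-(1-r_j)1(j\in R)$ satisfy
$E\|\rho\|^2\leq\Delta(r)/2$.
\item[(iv)] Suppose that $r_j\leq1-\beta$ for all $j$, where $\beta>0$, and that $S$ is a discrete
variable with entropy $H(S)$ that is conditionally independent of $X$ given $R$. Then
\[
\beta^2E\|E(1_R\mid S)\|^2\leq\Delta(r)+H(S).
\]
In particular, $\beta^2\|E1_R\|^2\leq\Delta(r)$.
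\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Jensen's inequality applied to \eqref{eq:def}. In (ii), the unconditional law of
$(X,R)$ is that of the rule run at $p$, so
\[
E\Delta(r)-\Delta(p)=E\log\frac{r^R\pi^p(R)}{p^R\pi^r(R)}
\leq\log E\sum_b\pi^p(b)\frac{r^b}{p^b}=0 .
\]
The planted law is a product measure, so the divergence from it is at least the sum of the marginal
divergences. By Pinsker's inequality this sum is at least $2\|\rho\|^2$, which proves (iii). The
same argument gives $2E\|E(1_X\mid S)-r\|^2\leq I(X;S)\leq H(S)$, where $I$ is mutual information.
By conditional independence,
\[
(1-r_j)\pr(j\in R\mid S)=\{\pr(j\in X\mid S)-r_j\}-E(\rho_j\mid S).
\]
Squaring, summing over $j$ and using (iii) gives (iv).
\end{proof}

\section{Two selection rules}

\subsection{A black edge with no frequent vertex}

We first fix the colours on a set $Q$ of vertices. A subset $Y$ of $Q$ is reserved for the white
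edge. It contains slightly more than the white vertices of $Q$, and this margin will ensure that a
white edge almost always exists. For any set $s$, write $s^\circ=s\setminus Q$.

\begin{proposition}\label{prop:black}
After exchanging $\cA$ and $\cB$ if necessary, there are sets $Y\subseteq Q\subseteq V$ and a
selection rule on $V^\circ$, with selected set $A^\circ$, that have the following properties when
the rule is run at $1/2$.
\begin{enumerate}
\item[(i)] The deficiency is at most $16D$, and $\pr(i\in A^\circ)\leq D^3/k$ for every
$i\in V^\circ$.
\item[(ii)] With probability at least $1/4$, $A^\circ=a^\circ$ for some $a\in\cA$ with
$a\cap Y=\emptyset$.
\item[(iii)] With $\cA_Y=\{a\in\cA:a\cap Y=\emptyset\}$ and $\cB_Y=\{b\in\cB:b\cap Q\subseteq Y\}$,
\[
\sum_{b\in\cB_Y}(1/2+\delta)^{|b^\circ|}\leq e^{4D},\qquad
\sum_{a\in\cA_Y}(1/2-\delta)^{|a^\circ|}\leq e^{-D/2}.
\]
\end{enumerate}
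\end{proposition}

\begin{proof}
Let $X$ be the black set of a uniform colouring. By (a) and symmetry we may assume that $X$
contains a member of $\cA$ with probability at least $1/2$. Let $A$ be the first such member in a
fixed order, or the empty set if there is none. By Lemma~\ref{lem:def}(i), this rule has deficiency
at most $\log(1+e^D)\leq2D$.

Query vertices one at a time. As long as some unqueried vertex belongs to $A$ with conditional
probability greater than $D^3/k$, given the answers so far, reveal the colour of the first such
vertex. Let $Q$ be the set of queried vertices. Given the answers, $X\setminus Q$ is uniform, and
$A^\circ=A\setminus Q$ defines a selection rule on $V^\circ$ whose inclusion probabilities are at
most $D^3/k$. Let $\Delta^\circ$ be its deficiency.

Apply the chain rule to the divergence that defines the deficiency of $A$, taking first the queries
and then $X\setminus Q$. By convexity of divergence, the last term has expectation at least
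$E\Delta^\circ$. Consider a query of a vertex $i$ that has conditional probability $\mu$ of
belonging to $A$. Its colour is fair given the earlier answers, so
\[
\pr(i\in X\mid A,\text{ earlier answers})-\{1+1(i\in A)\}/2
\]
has conditional mean $-\mu/2$. By the inequalities of Pinsker and Jensen, the query contributes at
least $\mu^2/2\geq\mu D^3/(2k)$. The sum of $\mu$ over the queries has expectation $E|A\cap Q|$.
Hence
\begin{equation}\label{eq:query}
E\Delta^\circ\leq2D,\qquad E|A\cap Q|\leq4k/D^2 .
\end{equation}

Let $G$ contain each vertex of $X$ independently with probability $2\delta$, and put
$Y^*=(V\setminus X)\cup G$ and $Y=Y^*\cap Q$. The set $Y^*$ contains each vertex independently with
probability $1/2+\delta$. Let $\mathcal G$ be generated by the answers and $G\cap Q$. Conditionally
on $\mathcal G$, the two sums in (iii) are the expected number of members of $\cB$ inside $Y^*$ and
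the expected number of members of $\cA$ disjoint from $Y^*$. Their means are therefore at most
$e^D(1+2\delta)^k\leq e^{3D}$ and $e^D(1-2\delta)^k\leq e^{-D}$. By Markov's inequality and
\eqref{eq:query}, the probability that (i) or (iii) fails is at most $1/8+e^{-D}+e^{-D/2}<1/4$.

Finally, \eqref{eq:query} gives $\pr(A\cap Y\neq\emptyset)\leq2\delta E|A\cap Q|\leq8/D$. Thus
$\pr(A\neq\emptyset,\ A\cap Y=\emptyset\mid\mathcal G)$ has mean at least $1/2-8/D$, and so is at
least $1/4$ with probability at least $1/4$. Some outcome of $\mathcal G$ therefore satisfies all
three statements.
\end{proof}

From now on $Q$, $Y$ and this rule are fixed.

\subsection{A white edge with no frequent pairs}

A fractional matching $z$ assigns non-negative weights to pairs of distinct vertices, with total
weight at most one at each vertex. Write $z(s)$ for the total weight of the pairs contained in $s$.
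For a $k$-set this can be as large as $k/2$. We shall choose the white edge so that its mean is at
most $D^6$ for every $z$. The tool is a random deletion of vertices that is especially likely to
destroy the sets with large $z(s)$, and gives no advantage to sets of the other colour.

\begin{lemma}\label{lem:thin}
Let $z$ be a fractional matching on a finite set $x$, and let $0<\kappa\leq1/2$. There is a random
subset $x'$ of $x$ such that, for every $s\subseteq x$,
\[
\pr(s\cap x'=\emptyset)\leq\kappa^{|s|},\qquad
\pr(s\subseteq x')\leq(1-\kappa)^{|s|}\exp\{-\kappa^2z(s)/20\}.
\]
\end{lemma}

\begin{proof}
Grow a matching during the time interval $[0,1]$. Each pair $f$ has an independent Poisson clock of
rate $z_f$, and it joins the matching if its clock rings while both its ends are unmatched. Fix
$s$. Let $N_t$ be the number of pairs of the matching inside $s$, and let $\Lambda_t$ be the total
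weight of the pairs inside $s$ with both ends unmatched. Adding an available pair $f$ lowers
$\Lambda_t$ by some $\ell_f\leq2$. Moreover, $\sum_fz_f\ell_f\leq2\Lambda_t$, because each pair
meets pairs of total weight at most two.

Put $g=\kappa^2$ and $c_t=g(1-t)/20$. When $f$ is added, $\exp(-gN_t-c_t\Lambda_t)$ is multiplied by
at most $e^{-g/2}\leq1-g/4$ if $f\subseteq s$, and by at most $1+2c_t\ell_f$ otherwise. Its drift
divided by its value is therefore at most $(g/20-g/4+4c_t)\Lambda_t\leq0$. It is a supermartingale,
and $E\exp(-gN_1)\leq\exp\{-gz(s)/20\}$.

Given the final matching, delete each unmatched vertex with probability $\kappa$. From each matched
pair delete the first end only, the second end only, or neither, with probabilities $\kappa$,
$\kappa$ and $1-2\kappa$. Make these choices independently, and let $x'$ be what remains. The first
inequality is immediate. The second follows from $1-2\kappa\leq(1-\kappa)^2e^{-g}$.
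\end{proof}

\begin{proposition}\label{prop:white}
Let $p=1/2+\theta$. There is a selection rule on $V^\circ$, with selected set $B^\circ$ of size at
most $k$, that has the following properties.
\begin{enumerate}
\item[(i)] When the rule is run at $p$, with probability at least $1-3e^{-D/2}$ we have
$B^\circ=b^\circ$ for some $b\in\cB_Y$.
\item[(ii)] At every $r$ the deficiency is at most $\log\{1+2Z(r)\}$, where $Z$ is a multilinear
polynomial with non-negative coefficients and $Z(p)\leq e^{4D}$.
\item[(iii)] At every $r$, and for every fractional matching $z$, $Ez(B^\circ)\leq D^6$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda=(1/2+\delta)/p$, $\kappa=1-\lambda$ and $\gamma=\kappa^2/20$, so that
$\theta\leq\kappa\leq2\theta$. For $x\subseteq V^\circ$ define
\[
Z_+(x)=\sum_{b\in\cB_Y:\,b^\circ\subseteq x}\lambda^{|b^\circ|},\qquad
Z_-(x)=\sum_{a\in\cA_Y}\kappa^{|a^\circ\cap x|},
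\]
and let $Z(r)=\sum_{b\in\cB_Y}\lambda^{|b^\circ|}r^{b^\circ}$. When $X$ is drawn at $p$, the means of
$Z_+(X)$ and $Z_-(X)$ are the two sums in Proposition~\ref{prop:black}(iii), and the first equals
$Z(p)$. Call $x$ good if $Z_+(x)\leq e^{5D}$ and $Z_-(x)\leq1/2$. Then $X$ is good with probability
at least $1-3e^{-D/2}$.

Fix a good $x$ and a fractional matching $z$ on $x$. Draw $x'$ by Lemma~\ref{lem:thin}, and colour
$Y\cup x'$ white and the rest of $V$ black. The probability that some member of $\cA$ is black is
at most $Z_-(x)\leq1/2$. By (a), some member of $\cB$ is white with probability at least $1/2$, and
so
\[
\Phi(z)=\sum_{b\in\cB_Y:\,b^\circ\subseteq x}\lambda^{|b^\circ|}\exp\{-\gamma z(b^\circ)\}\geq1/2 .
\]
Let $z^*$ minimize $\Phi$ over the compact convex set of fractional matchings on $x$. Draw $B$ with
probability proportional to its term in $\Phi(z^*)$, and let $\pi_x$ be the law of $B^\circ$. The
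first-order condition at $z^*$ gives $Ez(B^\circ)\leq Ez^*(B^\circ)$ for every $z$. By Jensen's
inequality,
\[
\exp\{\gamma Ez^*(B^\circ)\}\leq E\exp\{\gamma z^*(B^\circ)\}=Z_+(x)/\Phi(z^*)\leq2e^{5D}.
\]
Thus $Ez(B^\circ)\leq6D/\gamma\leq120D^5\leq D^6$ under $\pi_x$.

If $x$ is not good, let $\pi_x$ select the empty set. Parts (i) and (iii) follow. Each $b$ is drawn
with probability at most $2\lambda^{|b^\circ|}$, so Lemma~\ref{lem:def}(i) gives (ii).
\end{proof}

\section{Separating the two edges}

\subsection{The response of a selection rule}

The derivative of $\pr(i\in R)$ with respect to $r_j$ is
$\cov\{1(i\in R),1(j\in X)\}/\{r_j(1-r_j)\}$. The next result shows that, for rules like that of
Proposition~\ref{prop:white}, the off-diagonal part of this response is close to a matrix of low
rank. Here low means small compared with $k^2$, the scale of the number of vertices over which the
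black edge is spread.

\begin{proposition}\label{prop:rank}
Let a selection rule with $|R|\leq k$ be run at $r$. Suppose that $r_j\leq1-1/L$ for all $j$, that
$\Delta(r)\leq L$, and that $Ez(R)\leq L$ for every fractional matching $z$. Let
\[
C_{ij}=\cov\{1(i\in R),1(j\in X)\}\quad(i\neq j),\qquad C_{ii}=0 .
\]
Then $\|C-C'\|\leq1/L$ for some matrix $C'$ of rank at most $k^2/L$.
\end{proposition}

The proof is in the Appendix. By linear programming duality, the condition on matchings makes most
of the probabilities $\pr(i,j\in R)$ small. If the matrix of these probabilities were far from low
rank, then a small random sample of $R$ would predict the rest of $R$ better than
Lemma~\ref{lem:def}(iv) allows.

\subsection{Coupling the two colourings}

We generate the inputs of the two rules from normal vectors. For real $w$ let
\[
\psi(w)=\max\{2\theta,\min(1-2\theta,\ 1/2+w/\theta)\},\qquad \chi(w)=1+\theta-\psi(w),
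\]
and apply these functions to vectors entry by entry. Both have Lipschitz constant $1/\theta$, and
$\chi$ takes values in $[3\theta,1-\theta]$. Also $\psi\chi\leq3\theta$ outside
$[-\theta/2,\theta/2]$. For a standard normal variable $\xi$, therefore,
\begin{equation}\label{eq:psi}
E\psi(\xi)=1/2,\qquad E\chi(\xi)=p,\qquad E\{\psi(\xi)\chi(\xi)\}\leq4\theta .
\end{equation}
For $w\in\mathbb R^{V^\circ}$, run the rule of Proposition~\ref{prop:black} at $\psi(w)$ and that of
Proposition~\ref{prop:white} at $\chi(w)$, and define $u(w)$ and $v(w)$ by
\begin{equation}\label{eq:uv}
\pr(i\in A^\circ)=\psi(w_i)u_i(w),\qquad \pr(i\in B^\circ)=\chi(w_i)v_i(w).
\end{equation}
A vertex can be selected only if it is in the input. Hence $u_i$ and $v_i$ are conditional
probabilities given that $i$ is in the input, and neither depends on $w_i$.

\begin{proposition}\label{prop:couple}
There is a coupling of two standard normal vectors $W$ and $W'$ in $\mathbb R^{V^\circ}$ such that
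$E\|W-W'\|^2\leq2k^2/L$ and, for every bounded measurable vector-valued function $G$,
\begin{equation}\label{eq:decor}
E\ip{G(W)}{v(W')}\leq\ip{EG(W)}{Ev(W')}+2D^6L^{-1}\{E\|G(W)\|^2\}^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $W'(t)$ and $W''(t)$ $(0\leq t\leq1)$ be independent standard Brownian motions in
$\mathbb R^{V^\circ}$, with joint filtration $\mathcal F_t$, and put $W'=W'(1)$. The martingale
$r(t)=E\{\chi(W')\mid\mathcal F_t\}$ has independent entries, each with mean $p$ and values in
$[3\theta,1-\theta]$. It satisfies ${\rm d}r_j=\zeta_j\,{\rm d}W'_j$ with $|\zeta_j|\leq1/\theta$.

The function $v_i$ is a multilinear polynomial in the $\chi(w_j)$ $(j\neq i)$, and
$E\{v_i(W')\mid\mathcal F_t\}$ is the same polynomial evaluated at $r(t)$. By It\^o's formula,
\[
v(W')=Ev(W')+\int_0^1J_t\,{\rm d}W'(t),\qquad
(J_t)_{ij}=\frac{(C_t)_{ij}\,\zeta_j}{r_i\,r_j(1-r_j)},
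\]
where $C_t$ is the matrix of Proposition~\ref{prop:rank} for the white rule run at $r(t)$. Thus
$J_t$ is $C_t$ multiplied on each side by a diagonal matrix, and the product of the operator norms
of these two matrices is at most $\theta^{-3}=D^6$.

Let $\Pi_t$ be the orthogonal projection onto the span of the first $\lfloor k^2/L\rfloor$ right
singular vectors of $J_t$, chosen measurably; take $\Pi_t=I$ if the dimension is smaller than this.
Since $EZ\{r(t)\}=Z(p)\leq e^{4D}$, the event $Z\{r(t)\}\leq e^{5D}$ has probability at least
$1-e^{-D}$. On this event Proposition~\ref{prop:white} supplies the conditions of
Proposition~\ref{prop:rank}, so the Eckart--Young theorem gives $\|J_t(I-\Pi_t)\|\leq D^6/L$. Off
it, Bessel's inequality applied to each row gives $\|C_t\|^2\leq k$. Therefore
\begin{equation}\label{eq:J}
E\int_0^1\|J_t(I-\Pi_t)\|^2\,{\rm d}t\leq D^{12}(L^{-2}+ke^{-D})\leq4D^{12}L^{-2}.
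\end{equation}

Define $W(0)=0$ and ${\rm d}W(t)=(I-\Pi_t)\,{\rm d}W'(t)+\Pi_t\,{\rm d}W''(t)$. By L\'evy's
characterization, $W(t)$ is a standard $\mathcal F_t$-Brownian motion. With $W=W(1)$,
\[
E\|W-W'\|^2=2E\int_0^1\tr(\Pi_t)\,{\rm d}t\leq2k^2/L .
\]
By martingale representation, $G(W)=EG(W)+\int_0^1K_t\,{\rm d}W(t)$ with
$E\int_0^1\|K_t\|^2\,{\rm d}t\leq E\|G(W)\|^2$. The covariation of $W(t)$ and $W'(t)$ has density
$I-\Pi_t$, so
\[
E\ip{G(W)}{v(W')}-\ip{EG(W)}{Ev(W')}=E\int_0^1\ip{K_t}{J_t(I-\Pi_t)}\,{\rm d}t .
\]
The Cauchy--Schwarz inequality and \eqref{eq:J} give \eqref{eq:decor}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Take $W$ and $W'$ from Proposition~\ref{prop:couple}. Given them, independently run the black rule
at $\psi(W)$ and the white rule at $\chi(W')$. By \eqref{eq:psi}, the rules are marginally run at
$1/2$ and at $p$. By Propositions~\ref{prop:black}(ii) and~\ref{prop:white}(i), with probability at
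least $1/5$ we have $A^\circ=a^\circ$ and $B^\circ=b^\circ$ for some $a\in\cA_Y$ and $b\in\cB_Y$.
Such edges cannot meet in $Q$, so condition (b) implies
\begin{equation}\label{eq:lower}
E|A^\circ\cap B^\circ|\geq1/5 .
\end{equation}
We show that the left-hand side is $O(1/D)$.

Write $u=u(W)$ and $v=v(W')$. The black rule has deficiency at most $16D$ at $1/2$, and the white
rule has deficiency at most $5D$ at $p$. Since $u_i$ and $v_i$ do not depend on the $i$th
coordinate, $Eu_i=2\pr(i\in A^\circ)$ and $Ev_i=\pr(i\in B^\circ)/p$.
Proposition~\ref{prop:black}(i) and Lemma~\ref{lem:def}(iv), with $\beta=1/2$ and $\beta=1/3$, give
\begin{equation}\label{eq:means}
Eu_i\leq2D^3/k,\qquad \|Eu\|^2\leq256D,\qquad \|Ev\|^2\leq256D .
\end{equation}
Apply Lemma~\ref{lem:def}(iv) again, at $\psi(W)$ with $\beta=2\theta$ and at $\chi(W')$ with
$\beta=\theta$. Averaging by Lemma~\ref{lem:def}(ii), and using $\psi\geq2\theta$ and
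$\chi\geq3\theta$, we obtain
\begin{equation}\label{eq:norms}
E\|u\|^2\leq\frac{16D}{16\theta^4}=D^9,\qquad E\|v\|^2\leq\frac{5D}{9\theta^4}\leq D^9 .
\end{equation}

Let $\eta=D^{15}/k$, and define two functions of $W$ by $G_{1i}=\psi(W_i)\chi(W_i)u_i$ and
$G_{2i}=u_i1(u_i>\eta)$. The Lipschitz property of $\chi$ gives
\[
\psi(W_i)u_i\chi(W'_i)\leq G_{1i}+G_{2i}+\eta\theta^{-1}|W_i-W'_i| .
\]
By \eqref{eq:uv}, therefore,
\begin{equation}\label{eq:three}
E|A^\circ\cap B^\circ|\leq E\ip{G_1}{v}+E\ip{G_2}{v}
+\eta\theta^{-1}\{E\|W-W'\|^2E\|v\|^2\}^{1/2}.
\end{equation}
By Proposition~\ref{prop:couple} and \eqref{eq:norms}, the last term is at most $2^{1/2}D^{-3/2}$.
For the first two terms, \eqref{eq:psi}, \eqref{eq:means} and \eqref{eq:norms} give
\[
\|EG_1\|\leq4\theta\|Eu\|\leq64D^{-3/2},\qquad
\|EG_2\|^2\leq\sum_i\pr(u_i>\eta)E(u_i^2)\leq2D^{-12}D^9=2D^{-3}.
\]
Both $G_1$ and $G_2$ have norm at most $\|u\|$, so by \eqref{eq:decor} each of these terms is at
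most
\[
64D^{-3/2}\times16D^{1/2}+2D^6L^{-1}D^{9/2}=O(1/D).
\]
Thus \eqref{eq:three} contradicts \eqref{eq:lower} for large $k$. \hfill$\square$

\section{Discussion}

Theorem~\ref{thm:main} separates $m^*(k)$ from $m(k)$, but it leaves three matters unsettled. First,
it does not determine the exponential growth rate of $m^*(k)$. The proof needs $k$ to exceed a
fixed power of $D$, so it cannot give a bound of the form $(2+\varepsilon)^k$. Second, we have not
optimized $c$. Most of the loss comes from Proposition~\ref{prop:rank}, and a sharper low-rank
approximation would give a larger exponent. The threshold for $k$ is correspondingly enormous, and
the theorem says nothing about small $k$. Third, condition (b) enters only through
\eqref{eq:lower}. The rest of the argument applies to every small hypergraph that is not
two-colourable, and it would be interesting to know whether the selection rules constructed here
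also constrain $m(k)$.

\section*{Appendix: Proof of Proposition~\ref{prop:rank}}

Let $M=E(1_R1_R^\T)$ and $\mu_i=M_{ii}=\pr(i\in R)$. The matrix $M$ is positive semidefinite with
non-negative entries, and $\sum_i\mu_i\leq k$ and $\sum_jM_{ij}\leq k\mu_i$. By linear programming
duality, the condition on fractional matchings gives numbers $y_i\geq0$ such that
\[
\sum_iy_i\leq L,\qquad M_{ij}\leq y_i+y_j\quad(i\neq j).
\]
Throughout, $\sigma=L^{-66}$.

\textit{Step 1: frequent and rare vertices.}
At most $2k^2/L^2$ vertices have $\mu_i>L^2/k$ or $y_i>L^3/k^2$. Their rows and columns in $C$ form
a matrix of rank at most $4k^2/L^2$. We set these aside and restrict all matrices and vectors to the
remaining vertices, on which
\begin{equation}\label{eq:entry}
\mu_i\leq L^2/k,\qquad M_{ij}\leq2L^3/k^2\quad(i\neq j).
\end{equation}
If $\mu_i\leq\alpha/k$ on a set $F$ of vertices, then the corresponding block satisfies
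\[
\|M_{FF}\|^2\leq\sum_{i\in F}\mu_i^2+2\sum_{i\in F}y_i\sum_jM_{ij}\leq\alpha+2\alpha L\leq3\alpha L .
\]
Taking $\alpha=L^2$ gives $\|M\|\leq L^2$. Now let $F$ consist of the remaining vertices with
$\mu_i\leq L^{-13}/k$, and let $U$ consist of the others, so that $|U|\leq L^{13}k^2$. With $R'$ an
independent copy of $R$,
\[
\|M_{FU}\|^2=E(|R\cap R'\cap F|\,|R\cap R'\cap U|)\leq\|M_{FF}\|\,\|M_{UU}\|\leq2L^{-4}.
\]
Hence the entries of $M$ outside the block $U\times U$ have total norm at most $3L^{-2}$.

\textit{Step 2: the residuals.}
Let $N=E(1_R\rho^\T)$, with $\rho$ as in Lemma~\ref{lem:def}(iii). Its diagonal is zero, because
$\rho_i=0$ when $i\in R$. Conditioning on $R$ gives
\begin{equation}\label{eq:split}
C_{ij}=(1-r_j)M_{ij}+N_{ij}\quad(i\neq j).
\end{equation}
Let $P$ be the spectral projection of $M$ for the eigenvalues above $\sigma$. Its rank is at most
$\|M\|^2/\sigma^2\leq L^{136}$. For a unit vector $f$ with $Pf=0$, the Cauchy--Schwarz inequality
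gives $\{E(\ip{f}{1_R}\rho_j)\}^2\leq\sigma E(\rho_j^2)$. Maximizing over $f$ for each column $j$
and summing, we obtain $\|N-PN\|^2\leq\sigma E\|\rho\|^2\leq L^{-65}$.

It remains to approximate the off-diagonal part of $M_{UU}$. From now on all matrices and vectors
are restricted to $U$. Write $M=M_1+T$, where $M_1$ and $T$ are the spectral parts of the
restricted matrix for the eigenvalues above $\sigma$ and at most $\sigma$. Then $M_1$ has rank at
most $L^{136}$ and trace at most $\|M\|^2/\sigma\leq L^{70}$. By \eqref{eq:entry}, row $i$ of $M$
has squared norm at most $\mu_i^2+2L^3\mu_i/k\leq L^6/k^2$. The rows of $T$ are projections of the
rows of $M$ and satisfy the same bound. Also
\begin{equation}\label{eq:diag}
(M_1)_{ii}\leq(M^2)_{ii}/\sigma\leq L^{72}/k^2,\qquad \|\diag(M_1)\|^2\leq L^{142}/k^2 .
\end{equation}
Let $T_0=T-\diag(T)$. Both $T$ and $\diag(T)$ lie between $0$ and $\sigma I$, so
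$\|T_0\|_{\op}\leq\sigma$. Since $\ip{T}{M_1}=0$ and $T_{ii}\leq\mu_i$,
\begin{equation}\label{eq:T0}
\|T_0\|^2=\ip{T_0}{M}+\sum_iT_{ii}(M_1)_{ii}\leq\ip{T_0}{M}+L^{72}/k .
\end{equation}

\textit{Step 3: large entries of $T_0$.}
Fix $i\in U$. Let $f$ be row $i$ of $M_1$, with its entries of absolute value at most $L^{38}/k^2$
replaced by zero. Then $\sum_j|f_j|\leq k^2L^{-38}\|f\|^2$, and \eqref{eq:entry} gives
\[
f^\T M_1f\leq f^\T Mf\leq2L^{-73}k^2\|f\|^4+L^2k^{-1}\|f\|^2 .
\]
The Cauchy--Schwarz inequality for the positive semidefinite matrix $M_1$, with \eqref{eq:diag},
now gives
\[
\|f\|^4=(M_1f)_i^2\leq(M_1)_{ii}\,f^\T M_1f\leq2L^{-1}\|f\|^4+L^{74}k^{-3}\|f\|^2 .
\]
Thus $\|f\|^2\leq2L^{74}/k^3$.

Let $T_1$ be $T_0$ with its entries of absolute value above $2L^{38}/k^2$ replaced by zero. By
\eqref{eq:entry}, each removed entry satisfies $|(M_1)_{ij}|\geq|T_{ij}|/2>L^{38}/k^2$. Summing the
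bound on $\|f\|^2$ over the rows, we obtain
\begin{equation}\label{eq:clip}
\|T_0-T_1\|^2\leq8L^{87}/k\leq\sigma^2,\qquad \|T_1\|_{\op}\leq2\sigma .
\end{equation}

\textit{Step 4: predicting the selected set from a sample.}
Let $S$ contain each vertex of $R\cap U$ with probability $q=L^{51}/k$, independently given $(X,R)$.
For $i\in U$ we have $q\mu_i\geq e/k^2$, so subadditivity of entropy gives
\[
H(S)\leq\sum_{i\in U}q\mu_i\log\{e/(q\mu_i)\}\leq2L^{51}\log k\leq L^{52}/2 .
\]
By Lemma~\ref{lem:def}(iv) with $\beta=1/L$, every vector $\phi$ that is a function of $S$ satisfies
\begin{equation}\label{eq:predict}
(E\ip{\phi}{1_R})^2\leq L^{54}E\|\phi\|^2 .
\end{equation}

Put $h=T_11_R$ and $\hat h=q^{-1}T_11_S$, so that $E(\hat h\mid R)=h$. Then
\[
E\|h\|^2=\tr(T_1MT_1)\leq\|T_1\|_{\op}\|T_1\|\,\|M\|\leq2L^{-62}.
\]
Given $R$, the error $\hat h_i-h_i$ is a sum of independent centred variables, each of absolute
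value at most $2L^{-13}/k$. Their total variance is at most $\nu_i=q^{-1}\sum_{j\in R\cap U}(T_1)_{ij}^2$.
Let $t_i=\sum_j(T_1)_{ij}^2$, so that $t_i\leq L^6/k^2$ and $\sum_it_i\leq L^4$. By
\eqref{eq:entry}, $E\nu_i\leq L^{-49}t_i$ and
\[
E(\nu_i^2)\leq q^{-2}\bigl(2L^3k^{-2}t_i^2+L^2k^{-1}\times4L^{76}k^{-4}t_i\bigr)
\leq3L^{-93}k^{-2}t_i .
\]
Expanding the fourth moment of the sum gives
\[
\sum_iE(\hat h_i-h_i)^4\leq\sum_i\{3E(\nu_i^2)+4L^{-26}k^{-2}E\nu_i\}\leq5L^{-71}k^{-2}.
\]

Let $\tau=L^{-4}/k$ and $\phi_i=\mathrm{sign}(\hat h_i)\max(|\hat h_i|-\tau,0)$. Then $\phi$ is a
function of $S$, and $|\phi_i|\leq|h_i|+(\hat h_i-h_i)^2/\tau$. Therefore
$E\|\phi\|^2\leq4L^{-62}+10L^{-63}\leq5L^{-62}$, and \eqref{eq:predict} gives
$E\ip{\phi}{1_R}\leq3L^{-4}$. Since $|\phi_i-\hat h_i|\leq\tau$ and $|R|\leq k$,
\[
\ip{T_1}{M}=E\ip{\hat h}{1_R}\leq E\ip{\phi}{1_R}+\tau k\leq4L^{-4}.
\]
With \eqref{eq:T0} and \eqref{eq:clip}, this shows that
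$\|T_0\|^2\leq4L^{-4}+\sigma L^2+L^{72}/k\leq9L^{-4}$.

\textit{Step 5: assembling the approximation.}
The off-diagonal part of $M_{UU}$ is $M_1-\diag(M_1)+T_0$. Let $C'$ be the sum of three matrices,
each extended by zeros: the rows and columns set aside in Step~1, the matrix $PN$, and the matrix
with entries $(1-r_j)(M_1)_{ij}$. Its rank is at most $4k^2/L^2+2L^{136}\leq k^2/L$. By
\eqref{eq:split},
\[
\|C-C'\|\leq3L^{-2}+L^{-65/2}+L^{71}/k+3L^{-2}\leq1/L .\qquad\square
\]

\end{document}
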